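# Universal purification in local monitored Clifford circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the entropy of a ring of $N$ qudits of prime dimension $q$, evolving under a brickwork of random Clifford gates and measured at a small constant rate, as the size and the depth go to infinity together. We prove that on an exponentially long time scale the entropy converges to the pure death process with rates $q^k-q^{-k}$ started from infinity. This establishes, for weak monitoring and every prime $q$ including qubits, the universality predicted by Magni–Gerbino–Turkeshi–De Luca. We view the circuit as a long product of random linear relations over $\mathbb F_q$, and adapt Van Peski's method for $p$-adic matrix products of computing and inverting a triangular family of observables. His limit law reappears at early times.

**Contents.** 1. Introduction. 2. Symplectic background. 3. Observables and their inversion. 4. Walls. 5. Two moments of the purity. 6. Loss of memory. 7. From observables to the limit process.

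## 1. Introduction

### 1.1. Preface.

A quantum system which is measured again and again forgets its initial state. If it starts maximally mixed, its entropy decreases to zero, and one says that it *purifies*. The standard setting for this is a monitored random circuit, in which layers of random nearest-neighbor gates alternate with measurements at a rate $p$. Work of Li–Chen–Fisher [9], Skinner–Ruhman–Nahum [14] and Gullans–Huse [7] identified a weakly and a strongly monitored regime, which for qubit Clifford circuits are numerically separated by $p_c\approx0.16$. In the weakly monitored regime, purification takes a time exponential in the size of the system.

De Luca–Liu–Nahum–Zhou [4] proposed that on this time scale the geometry is forgotten, so that purification follows a universal law, computable from products of large random matrices. Models without geometry were analyzed by Fidkowski–Haah–Hastings [5] and Bulchandani–Sondhi–Chalker [2]. For Clifford circuits, Magni–Gerbino–Turkeshi–De Luca [10] solved the model in which a uniform element of the *whole* Clifford group acts between consecutive measurements, and found that the entropy becomes an explicit death process. They predicted the same limit for local brickwork circuits, and supported this by simulations.

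We are not aware of a proof for any local circuit measured at a constant rate. The difficulty is that such a circuit has no time to scramble between measurements. Already a bounded number of consecutive layers without measurements is rarer than the events which drive purification. In this work we prove the prediction when the rate is a small constant.

**Definition 1.** Fix a prime $q$, a number $p\in(0,1)$, and an even integer $N$. Place a qudit of dimension $q$ at each site of $\mathbb Z/N\mathbb Z$, and start in the maximally mixed state. In step $\ell=1,2,\dots$, apply independent uniform Clifford gates to the pairs $(x,x+1)$ with $x\equiv\ell \pmod 2$, and then measure each qudit in the computational basis independently with probability $p$. Let $S_\ell$ be the von Neumann entropy in base $q$ after step $\ell$, conditionally on the outcomes.

The entropy $S_\ell$ is an integer, and does not depend on the outcomes.

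### 1.2. The limit theorem.

Throughout we write
$$t=1/q,\qquad \lambda_k=q^k-q^{-k},\qquad (a;t)_n=\prod_{i=0}^{n-1}(1-at^i).$$

**Definition 2.** Let $\mathsf e_1,\mathsf e_2,\dots$ be independent exponential variables with rates $\lambda_1,\lambda_2,\dots$. For $x>0$ let $\mathcal D_x=\min\{k\ge0:\sum_{i>k}\mathsf e_i\le x\}$. This is the Markov process which starts at infinity and jumps from $k$ to $k-1$ at rate $\lambda_k$.

**Theorem 1.1.** *For every prime $q$ there is $p_0>0$ such that the following holds for each fixed $p\in(0,p_0)$. There are numbers $T_N$ such that, as $N\to\infty$,*
$$(S_{\lfloor xT_N\rfloor})_{x>0}\longrightarrow(\mathcal D_x)_{x>0}$$
*in finite-dimensional distributions. In particular,*
$$\lim_{N\to\infty}\Pr(S_{\lfloor xT_N\rfloor}=k)=\sum_{j\ge k}c_{k,j}\,e^{-\lambda_jx},\tag{1.1}$$
*where*
$$c_{k,j}=\frac{(-1)^{j-k}\,t^{\binom{j-k}2}\,(-t;t)_{2j}}{(t^2;t^2)_k\,(t;t)_{j-k}\,(-t^{k+j};t)_{j-k}}.\tag{1.2}$$
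*Moreover $q^Ne^{-\varepsilon N}\le T_N\le q^Ne^{o(N)}$ for large $N$, where $\varepsilon=\varepsilon(p)\to0$ as $p\to0$.*

The limit does not depend on $p$, which enters only through $T_N$. Taking $k=0$ gives the law of the purification time.

**Corollary 1.2.** *In the setting of Theorem 1.1, $\min\{\ell:S_\ell=0\}/T_N$ converges in distribution to $\sum_{i\ge1}\mathsf e_i$.*

**Remark 1.** The process $\mathcal D$, and the Laplace transform of (1.1), are due to [10]. What is new is that they govern the local circuit. The prediction is expected to hold for all $p<p_c$, and our $p_0$ is far smaller than $p_c$. The simulations in [10] also use slightly different conventions, with open boundaries and measurements after every second layer.

### 1.3. Comparison with matrix products.

Van Peski [16] showed that the corank of a long product of uniform matrices over a finite field has fluctuations of constant order. They are described by the $\mathbb Z$-valued random variables
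$$\Pr(\mathcal L_{t,\chi}=y)=\frac1{(t;t)_\infty}\sum_{m\ge0}\frac{(-1)^mt^{\binom m2}}{(t;t)_m}\,e^{-\chi t^{y-m}},\qquad\chi>0.$$
The same law describes the circuit at times which are small on the scale $T_N$.

**Corollary 1.3.** *In the setting of Theorem 1.1,*
$$\lim_{x\to0}\ \limsup_{N\to\infty}\ \sup_{k\in\mathbb Z}\big|\Pr(S_{\lfloor xT_N\rfloor}=k)-\Pr(\mathcal L_{t,x}=-k)\big|=0.$$

This identifies the fluctuations, periodic in $\log_qx$, which were found in [10] and observed there to be invisible to integer moments. Indeed, the leading small-$x$ moments in [10] form exactly the sequence shown in [16] to give an indeterminate moment problem.

### 1.4. Techniques.

The main idea is taken from [16]. There, probabilities are not computed directly. They are written as explicit linear combinations of expectations of skew Hall–Littlewood observables, which are normalized group moments in the sense of [13], and these expectations behave simply under products. Our observables are
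$$f_j(k)=\frac{(t^{k-j+1};t)_j}{(-t^{k+1};t)_j},\qquad\phi_j(\ell)=\mathbb E f_j(S_\ell).\tag{1.3}$$
The numerator of $f_j$ is the $q$-Pochhammer factor of the one-column observable in [16], and the denominator comes from the symplectic structure. We will see that $\phi_j(\ell)$ is the probability that $j$ randomly encoded qudits survive $\ell$ steps, and that $\Pr(S_\ell=k)=\sum_jc_{k,j}\phi_j(\ell)$. A question about an entropy which comes down from $N$ thus becomes a question about a bounded number of encoded qudits.

Unlike in [16], there is no exact formula for $\phi_j$, and two further ingredients replace it. First, we show that $\phi_j$ is asymptotically multiplicative in time. The reason is that a single rare patch of the circuit, of polylogarithmic size, makes the encoded qudits *exactly* uniform. Second, we show that encoded qudits are lost one at a time, which determines the ratios of the decay rates.

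Both steps rest on a Peierls estimate, in which we average over the gates on a contour and use only a dimension count for the rest of the circuit. The closest rigorous precedent we know is the self-avoiding walk bound of McGinley–Ho–Malz [11] for shallow two-dimensional circuits. The second step also uses the random walk description of operator fronts [12, 17], and was guided by the membrane picture of Jonay–Huse–Nahum [8].

### 1.5. Outline.

Section 2 translates the circuit into linear algebra, and Section 3 inverts the observables. Section 4 contains the Peierls estimate, which Section 5 refines to bound two moments of the purity $q^{-S_\ell}$. Section 6 treats the evolution of encoded qudits, and Section 7 proves the results above.

Constants $C,c>0$ may change from line to line, and $N$ is always large. In Sections 4 and 5 these constants depend only on $q$. Afterwards they may also depend on $p$ and $j$.

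## 2. Symplectic background

All vector spaces are over $\mathbb F_q$. We use Witt's extension theorem and the following standard facts [15]. A symplectic space of dimension $2w$ has $\prod_{i=1}^w(1+q^i)$ Lagrangian subspaces. Its symplectic group has order $q^{w^2}\prod_{i=1}^w(q^{2i}-1)$, and each element is a product of at most $4w$ transvections. By transitivity, a uniform Lagrangian contains a given nonzero vector with probability $1/(q^w+1)$, and a given independent pair with probability at most $q^{1-2w}$.

**Lemma 2.1.** *Let $\Psi\subset E\oplus W$ be Lagrangian, and put $I=\Psi\cap E$ and $I'=\Psi\cap W$.*

*(a) The projections of $\Psi$ to $E$ and $W$ are $I^\perp$ and $I'^\perp$, and $\Psi$ induces an isomorphism $I^\perp/I\to I'^\perp/I'$ which negates the form.*

*(b) If $G\subset W$ is Lagrangian, then $\Psi[G]=\{a:(a,b)\in\Psi\text{ for some }b\in G\}$ is a Lagrangian of $E$ containing $I$.*

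*(c) If $G$ is uniform, then $\Psi[G]/I$ is a uniform Lagrangian of $I^\perp/I$.*

*Proof.* The projections lie in $I^\perp$ and $I'^\perp$, and their dimensions sum to $2\dim\Psi-\dim I-\dim I'=\dim I^\perp+\dim I'^\perp$. This gives (a). The isomorphism identifies $\Psi[G]/I$ with the Lagrangian $(G\cap I'^\perp+I')/I'$, which gives (b). By Witt's theorem every isometry of $I'^\perp/I'$ lifts to $W$, which gives (c). ∎

A *relation* $R:E\to W$ is a Lagrangian of $E\oplus W$, with the form on $E$ negated. We will not record such signs. We write $\ker R=R\cap E$ and $R(0)=R\cap W$, and define
$$\operatorname{rk}R=\tfrac12\dim E-\dim\ker R=\tfrac12\dim W-\dim R(0).$$

A *network* is a collection of relations with some of their legs joined. A *history* of the network assigns vectors to all legs so that all relations hold. By Lemma 2.1(b), the values of the histories on the open legs form a Lagrangian. In particular relations can be composed, and composition does not increase rank.

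We now recall the stabilizer formalism [6]; see [3] for its form in terms of relations and [1] for the spacetime point of view. The Pauli operators of a qudit modulo phases form a symplectic plane $V$, and the diagonal ones form a line $Z$. The state of the circuit is described by an isotropic subspace $I\subset V^N$, and has entropy $N-\dim I$. A gate acts on $I$ by a uniform element of $\mathrm{Sp}(V^2)$. Measuring site $x$ replaces $I$ by $(I\cap Z_x^\perp)+Z_x$.

The circuit is therefore a network. A gate carries the graph of its symplectic map, an unmeasured wire carries the identity, and a measured wire carries the relation $Z\oplus Z$. If $R_{a,b}:V^N\to V^N$ is the relation of the steps $a+1,\dots,b$, then
$$S_\ell=\operatorname{rk}R_{0,\ell}.$$
Up to a rotation of the ring, the law of $R_{a,b}$ depends only on $b-a$.

## 3. Observables and their inversion

In this section we establish the exact properties of the functions $f_j$ in (1.3). Let $L_j$ be a symplectic space of dimension $2j$. A *code* is a relation $X:L_j\to V^N$. We think of $\operatorname{rk}(R_{0,\ell}X)$ as the number of encoded qudits which survive $\ell$ steps.

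**Lemma 3.1.** *Let $R:V^N\to W$ be a relation of rank $k$, and let $X:L_j\to V^N$ be a uniform code. Then $RX/R(0)$ is a uniform Lagrangian of $L_j\oplus R(0)^\perp/R(0)$, and $\Pr(\operatorname{rk}RX=j)=f_j(k)$. If $j=2$, then $\Pr(\operatorname{rk}RX=0)\ge q^{-2k}$.*

*Proof.* The first claim is Lemma 2.1(c) for $\Psi=\mathrm{id}\oplus R$. A Lagrangian of $L_j\oplus L_k$ has rank $j$ when it meets $L_j$ trivially. Such a Lagrangian is specified by an isotropic $I'\subset L_k$ of dimension $k-j$ and a form-negating isomorphism $L_j\to I'^\perp/I'$. For $k\ge j$ the number of choices is
$$\frac{\prod_{i=j+1}^k(q^{2i}-1)}{\prod_{i=1}^{k-j}(q^i-1)}\cdot q^{j^2}\prod_{i=1}^j(q^{2i}-1).$$
Dividing by $\prod_{i=1}^{k+j}(1+q^i)$ gives $f_j(k)$. For $k<j$ both sides vanish.

Rank zero means that the Lagrangian is a direct sum. For $j=2$ this has probability $(1+q)(1+q^2)/((1+q^{k+1})(1+q^{k+2}))\ge q^{-2k}$. ∎

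**Proposition 3.2.** *For all $k,k'\ge0$,*
$$\mathbb 1(k'=k)=\sum_{j\ge k}c_{k,j}f_j(k'),\qquad\text{and}\qquad |c_{k,j}|\le Ct^{\binom{j-k}2}.\tag{3.1}$$
*The death process moves from $k'$ to $k$ in time $x$ with probability $\sum_{j\ge k}c_{k,j}e^{-\lambda_jx}f_j(k')$, and $\Pr(\mathcal D_x=k)$ is the right side of (1.1).*

*Proof.* The bound is clear from (1.2). Direct substitution, with $c_{k,j}=0$ for $k>j$, gives
$$\lambda_k\big(f_j(k-1)-f_j(k)\big)=-\lambda_jf_j(k),\qquad\lambda_{k+1}c_{k+1,j}-\lambda_kc_{k,j}=-\lambda_jc_{k,j},\qquad c_{j,j}f_j(j)=1.$$
So on any interval $\{0,\dots,n\}$, the vectors $f_j$ and $c_{\cdot,j}$ are right and left eigenvectors of the generator, with distinct eigenvalues $-\lambda_j$. Since $f_j(k)=0$ for $k<j$, their pairing is $c_{j,j}f_j(j)=1$. They therefore form inverse matrices, which gives (3.1) and the transition probabilities. Letting $k'\to\infty$ gives the last claim. ∎

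Expanding (1.3) in $t^k$, we also record that
$$\Big|1-f_j(k)-\frac{\lambda_j}{q-1}\,q^{-k}\Big|\le Cq^{-2k},\qquad 1-f_1(k)\ge q^{-k}.\tag{3.2}$$

## 4. Walls

In this section we show that a history which crosses a stretch of the circuit is unlikely to vanish on a long interval.

A *strip* consists of consecutive steps of the circuit. We draw it in a cylinder, with time running upward. The gates are the vertices of a square lattice turned by $45^\circ$, and the wires are its edges. The input wires are unmeasured edges ending on the bottom circle, and the output wires end on the top circle. A history assigns a vector to each half of each edge.

Given a history, call a vertex *active* if its four values are not all zero. Call an edge *occupied* if it is unmeasured and its value is nonzero. The active vertices and occupied edges form a graph, whose components are the *clusters*. The two halves of a measured edge are unrelated, so keeping the values on some clusters and replacing the rest by zero gives another history.

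A history *crosses* the strip if some cluster joins the bottom to the top. We will often use the following consequence of the preceding remark.

> $(\ast)$ If a history with input $a$ and output $b$ does not cross the strip, then $(a,0)$ and $(0,b)$ both belong to the relation of the strip.

**Proposition 4.1.** *Let $p$ be sufficiently small, and let $\beta=0.95$. Consider a network whose open legs have total dimension $2\kappa$, which contains $k$ disjoint random strips of height $M<N$ and is otherwise fixed. In each strip, prescribe $M$ consecutive input wires or $M$ consecutive output wires. The probability that some history crosses all $k$ strips, and vanishes on all prescribed wires, is at most $q^\kappa(CN\beta^M)^k$.*

### 4.1. Geometry.

A *wall* is a boundary curve of a thin neighborhood of a cluster, oriented with the cluster on its left. We only need two kinds: *arcs*, whose ends lie on the boundary circles, and noncontractible closed walls. A wall is *covering* if it is closed, or if it is an arc from the bottom to the bottom which bounds a disc on its left.

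We record a wall as a walk along occupied edges. Its *steps* are its traversals of edges between two vertices, and we write $n$ for their number. Each edge is traversed at most twice. At each visit to a vertex, the curve passes across $o\in\{0,1,2,3\}$ unoccupied half-edges on the right of the walk, and turns left by $(o-1)\pi/2$. We call these half-edges *outer*, and write $O$ for the set of them.

Of the four ways to continue at a visit, two keep the vertical direction and two are *reversals*. Let $r$ be the number of reversals. A reversal is *convex* if $o\ge2$, and we write $r_+$ for the number of these. At a convex reversal, both upper or both lower half-edges of an active vertex are outer. One of them has a nonzero value, so it lies on a measured edge.

A wall is a simple curve. Its total turning is therefore $0$ if it is closed. For an arc whose ends have been made vertical it is $0$ or $\pm\pi$, and it is $+\pi$ for a covering arc. Convex and nonconvex reversals carry the direction across the horizontal in opposite senses. Hence
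$$\big||O|-n\big|\le4,\quad r_+\ge\tfrac{r-1}2;\qquad\text{and}\qquad|O|\ge n,\quad r_+\ge\tfrac r2\quad\text{for covering walls.}\tag{4.1}$$

### 4.2. The weight of a wall.

The next lemma is the reason that no information about the interior of a cluster is needed.

**Lemma 4.2.** *Consider a network whose open legs form a space $E$ of dimension $2\kappa$. Let $F$ be a set of independent uniform gates, and fix the rest of the network. Let $P$ be a set of unmeasured edges with both ends in $F$, and let $O_0$ be a set of other half-edges at $F$. Consider the histories which are active on $F$, nonzero on each edge of $P$, and zero on $O_0$. The expected number of their distinct restrictions to $E$ and the half-edges at $F$ is at most*
$$q^\kappa(1-q^{-4})^{-|F|}(1-q^{-2})^{|P|}q^{-|O_0|}.$$

*Proof.* Delete $F$ and $P$. The remaining network does not depend on the gates in $F$. Its open legs are $E$ and $4|F|-2|P|$ half-edges, and its values on them form a Lagrangian. Those which vanish on $O_0$ form an isotropic subspace on the other legs, so they number at most $q^{\kappa+4|F|-2|P|-|O_0|}$.

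There are $(q^2-1)^{|P|}$ choices of values on $P$. A uniform gate sends a given nonzero vector to a given vector with probability at most $1/(q^4-1)$. Multiplying gives the bound. ∎

Let $\Gamma$ be a family of $k$ vertex-disjoint walls, with vertex set $F$, set of stepped edges $P$, and set of outer half-edges $O$. Put
$$\rho=\frac q{\sqrt{q^2+1}},\qquad\beta_0=\frac{2\rho}q\le\frac2{\sqrt5},\qquad u(\Gamma)=\Big(\frac{16}{15}\Big)^k\rho^{2|P|}q^{-|O|}.$$
Let $m$ be the number of outer half-edges on measured edges. Set $\xi(\Gamma)=q^m$ if every convex reversal has such a half-edge, and $\xi(\Gamma)=0$ otherwise.

Apply Lemma 4.2 with $O_0$ the unmeasured part of $O$, and use $|F|\le|P|+k$. Conditionally on everything but the gates in $F$, the expected number of restrictions of histories having the walls $\Gamma$ is at most
$$q^\kappa u(\Gamma)\,\xi(\Gamma).\tag{4.2}$$

An edge carries at most two outer half-edges, and $\xi\neq0$ forces $m\ge r_+$. So for every $\epsilon\in(0,1)$,
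$$\mathbb E\,\xi(\Gamma)\le\epsilon^{2r_+}\,\mathbb E(q\epsilon^{-2})^m\le\epsilon^{2r_+}(1+pq^2\epsilon^{-4})^{|O|}.\tag{4.3}$$
The right side is a product over the walls of $\Gamma$.

Now take $\epsilon=1/20$ and $pq^2\epsilon^{-4}\le1/100$. By (4.1) and $|P|\ge n/2$, a single wall contributes a factor at most $C\epsilon^r(1.01\rho/q)^n$ to $u(\Gamma)\mathbb E\xi(\Gamma)$. The sum of $\epsilon^r$ over walks with $n$ steps and a given start is at most $C(2+2\epsilon)^n$. As $1.01\cdot1.05\,\beta_0<\beta$, we conclude:
$$\text{the walls with }n\text{ steps and a given start contribute a total factor at most }C\beta^n.\tag{4.4}$$

*Proof of Proposition 4.1.* Consider one strip, and suppose that its prescribed interval is at the top; the other case is symmetric. Lift a crossing cluster to the universal cover, and fix a lift of the interval to the right of one of its top edges. Take the last top edge of the lifted cluster before this interval, and follow the wall along its right side.

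This wall cannot return to the top at or to the left of that edge, since it would then separate the cluster from the bottom. So it reaches the bottom, or returns to the top beyond the interval. In either case it is an arc with at least $M-1$ steps.

Thus the history has such an arc in each strip, and each arc has at most $2N$ possible starts. The result follows from (4.2), (4.4) and Markov's inequality. ∎

## 5. Two moments of the purity

The goal of this section is the following result. Part (a) shows that the purification time is exponential. Part (b) will imply that encoded qudits are lost one at a time.

**Proposition 5.1.** *(a) For every $\varepsilon>0$, if $p$ is sufficiently small then*
$$\mathbb Eq^{-S_\ell}\le\ell\,q^{-N}e^{\varepsilon N}\qquad\text{for all }\ell\ge1.$$
*The same holds if measurements are suppressed on any fixed set of edges.*

*(b) There is $\delta>0$ such that, if $p$ is sufficiently small, then*
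$$\mathbb Eq^{-2S_\ell}\le\ell^2q^{-N}e^{-\delta N}\qquad\text{for all }\ell\ge1.$$

We write $\Delta=N-S_\ell=\dim\ker R_{0,\ell}$. For (a) we count the elements of the kernel by their walls, and find that a typical wall moves at the speed
$$v=\frac{q^2-1}{q^2+1}.$$
This is also the speed at which operators spread. For (b) we use this coincidence to show that the gates along a typical wall, however they are chosen, cannot make $\Delta$ large.

### 5.1. The first moment.

For each nonzero $a\in\ker R_{0,\ell}$, choose a history with input $a$ and output zero, and keep only the clusters which meet the bottom. Let $\Gamma$ be the family of walls bordering the component of their complement which contains the top. We call such a family a *system*.

A system is either one closed wall, or a family of covering arcs which bound disjoint discs and so belong to different clusters. Its *base* $J$ is the set of all input wires in the first case, and the set of those in the discs in the second. The input $a$ vanishes off $J$.

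Leave the inputs in $J$ open, and require the other inputs and all outputs to lie in $Z$. This is a network with $\kappa=|J|$. Let $\mathcal N(\Gamma)$ be the number of restrictions counted in (4.2). Then
$$q^\Delta\le1+\sum_\Gamma\mathcal N(\Gamma),\qquad\mathbb E\big[\mathcal N(\Gamma)\mid\text{all but the gates in }F\big]\le q^{|J|}u(\Gamma)\xi(\Gamma).\tag{5.1}$$

Let $n$ and $r$ now denote the total numbers of steps and reversals of $\Gamma$. Every wall of a system has a reversal, so there are $k\le r$ walls. Given $C_1$ and $\theta$, call $\Gamma$ *tame* if $n\le C_1N$ and $r\le\theta N$.

**Lemma 5.2.** *There is $C_1$ such that for every $\theta>0$ and all sufficiently small $p$, the sum of $\mathbb E\mathcal N(\Gamma)$ over the systems which are not tame is at most $\ell e^{-N}$.*

*Proof.* There are at most $2^N+4N\ell$ choices for the starts of the walls, and $k\le N$. By (4.4), the systems with $n>C_1N$ contribute at most $\ell C^N\beta^{C_1N/2}$. This is small enough if $C_1$ is large.

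There are at most $\ell C^N$ systems with $n\le C_1N$. If $pq^2\epsilon^{-4}\le1$, each contributes at most $C^N\epsilon^r$ by (4.1) and (4.3). Choosing $\epsilon$ small in terms of $\theta$ disposes of those with $r>\theta N$. ∎

For tame systems we need sharper weights. If a wall traverses an edge twice, call the steps from one traversal to the other, inclusive, *erasable*. For a closed wall there are two such intervals, and we take the one which does not wind around the cylinder.

Because walls are simple curves, these intervals are nested or disjoint. Each has zero net displacement and contains a reversal, so there are at most $r$ maximal ones. Let $n_e$ be the number of erasable steps.

The *skeleton* of $\Gamma$ consists of the starts and lengths of its walls, the positions of its reversals, and its maximal erasable intervals. Tame systems have at most $\ell e^{\eta(\theta)N}$ skeletons, where $\eta(\theta)\to0$ as $\theta\to0$. A system is determined by its skeleton and the signs $\sigma\in\{\pm1\}^n$, where $\sigma_i=1$ if step $i$ goes to the left.

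Given the skeleton, let $\mathbf P$ be the product measure on signs under which an erasable step is uniform, and any other step is $+1$ with probability $q^2/(q^2+1)$. The latter steps have mean $v$.

**Lemma 5.3.** *Every system satisfies $q^{|J|}u(\Gamma)\le(2q^2)^r\beta_0^{\,n_e}\,\mathbf P(\sigma)$.*

*Proof.* A step which is not erasable uses an edge traversed only once, so $|P|\ge n-n_e/2$. By (4.1), $|O|\ge n$. The walls travel across the base from right to left, so the sum of $\sigma_i$ over the steps which are not erasable is at least $|J|-2k$.

Hence $q^{|J|}u(\Gamma)$ is at most $(2q^2)^k$ times a product over steps. An erasable step contributes $\rho/q=\beta_0/2$. Any other step contributes $\rho^2q^{\sigma_i-1}$, which is its probability under $\mathbf P$. ∎

*Proof of Proposition 5.1(a).* For tame $\Gamma$ we have
$$\mathbb E\,\xi(\Gamma)^2\le(1+pq^4)^{|O|}\le e^{CpN}.\tag{5.2}$$
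Sum Lemma 5.3 over signs and skeletons, and use (5.1) and Lemma 5.2. This gives
$$\mathbb Eq^\Delta\le1+\ell e^{-N}+\ell\,e^{\eta(\theta)N}(2q^2)^{\theta N}e^{CpN}.$$
Choose $\theta$ and then $p$ small. The bounds (4.3) and (5.2) remain valid when measurements are suppressed. ∎

### 5.2. A rank inequality.

Write $\Delta(\omega)$ for the value of $\Delta$ in a deterministic circuit $\omega$, and let $\mathcal Y$ be its set of measured edges. Fix a vector $z$ spanning $Z$. For $x\in\mathbb F_q^{\mathcal Y}$, place $x_yz$ on each edge $y\in\mathcal Y$. Propagate these vectors backward in time through the gates, ignoring the measurements, and add the results. We call this the *backward evolution* of $x$, and define the *forward evolution* in the same way.

Let $(Hx)_y$ be the symplectic pairing of $z$ with the backward evolution of $x$ just above $y$. Let $\Pi x$ be the input of the backward evolution. Histories with zero output are exactly the backward evolutions of elements of $\ker H$, so
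$$\Delta(\omega)=\dim\ker H-\dim(\ker H\cap\ker\Pi).\tag{5.3}$$
Elements of $\ker H\cap\ker\Pi$ correspond to histories with zero input and output. Up to sign, these are also forward evolutions. Since the gates preserve the form, the transpose of $H$ is described in the same way as $H$ by the forward evolution.

Removing a measurement deletes one column of $H$ and $\Pi$, and one row of $H$. By (5.3) this changes $\Delta$ by at most $2$.

**Lemma 5.4.** *Partition the vertices into $A,F,B$, with no edge between $A$ and $B$. Suppose no measured edge meets $F$, so that $\mathcal Y=\mathcal Y_A\sqcup\mathcal Y_B$. Let $U_A\subset\mathbb F_q^{\mathcal Y_A}$ and $U_B\subset\mathbb F_q^{\mathcal Y_B}$ be subspaces of codimension at most $d$. Suppose that the forward evolutions of $U_A$, and the backward evolutions of $U_B$, vanish at every vertex of $F$.*

*Let $\omega'$ be obtained from $\omega$ by changing the gates in $F$ arbitrarily. Let $\omega'_A$ and $\omega'_B$ be $\omega'$ with only the measurements $\mathcal Y_A$ and $\mathcal Y_B$ respectively. Then*
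$$\Delta(\omega)\le\Delta(\omega'_A)+\Delta(\omega'_B)+4d.$$

*Proof.* The backward evolution of an element of $U_B$ is the same in $\omega$ and $\omega'$, and vanishes on $A$. The forward evolution of an element of $U_A$ is the same in both, and vanishes on $B$.

Write $H$ in blocks, and let $H'_A,H'_B$ be the matrices of $\omega'_A,\omega'_B$. The first statement shows that the block column $\binom{H_{BB}}{H_{AB}}$ differs from $\binom{H'_B}0$ by rank at most $d$. The second shows that $H_{AA}-H'_A$ has rank at most $d$. So $H$ is within rank $2d$ of a block triangular matrix, and
$$\dim\ker H\le\dim\ker H'_A+\dim\ker H'_B+2d.$$

Next, take a history of $\omega'_B$ with zero input and output whose vector $x$ lies in $U_B$. It vanishes on $F\cup A$, so it is a history of $\omega$. The same holds with $A$ and $B$ exchanged. Thus the second term of (5.3) for $\omega$ is at least the sum of those for $\omega'_A$ and $\omega'_B$, minus $2d$. Subtracting gives the result. ∎

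### 5.3. The second moment.

*Proof of Proposition 5.1(b).* We choose constants in the following order: $\alpha$ small, $K$ large, $\theta\le\alpha/K$ small, and $p$ small. Since $S_\ell$ is nonincreasing, we may assume that $K$ divides $\ell$. Cut the circuit into *slabs* of $K$ steps.

**Regular systems.** A *passage* of a system is a run of $K$ consecutive visits which goes through a slab, with no reversal and no erasable step. It is *straight* if its first $s$ signs sum to within $\alpha K$ of $vs$, for every $s$. The cluster lies on the left of the wall. So whether a straight passage goes up or down, it recedes into the side of the cluster at speed about $v$ as time increases.

Call a tame system *regular* if $n_e\le\alpha N/K$ and at most $\alpha N/K$ of its passages are not straight.

A tame skeleton has at most $(C_1+1)N/K$ passages. Under $\mathbf P$, they fail to be straight independently, each with probability at most $2Ke^{-\alpha^2K/2}$ by Hoeffding's inequality. For large $K$, more than $\alpha N/K$ of them fail with probability at most $e^{-N/K}$. By Lemma 5.3 and (5.2), the tame systems which are not regular therefore contribute at most
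$$\ell\,e^{\varepsilon N}\big(\beta_0^{\alpha N/K}+e^{-N/K}\big)\tag{5.4}$$
to $\sum\mathbb E\mathcal N(\Gamma)$. Here $\varepsilon$ can be made arbitrarily small by the choice of $\theta$ and $p$.

**An unlikely event.** Fix a regular system $\Gamma$. Let $A$ be the set of vertices outside $F$ which lie in the top component of the complement of the walls. Let $B$ be the remaining vertices outside $F$. No edge joins $A$ to $B$. An edge from $F$ to $A$ begins with an outer half-edge, and an edge from $F$ to $B$ does not.

Let $\omega$ be the circuit, and obtain $\omega'$ by resampling the gates in $F$ independently. Call a measurement *near* if it is within distance $2K$ of $F$. Let $\omega'_A$ and $\omega'_B$ retain only the measurements in $A$ and $B$ respectively which are not near.

Call an edge on a slab boundary *fast* if, for some $s\le K$, the forward or backward evolution in $\omega'$ of some vector on it activates after $s$ steps a gate at horizontal distance more than $vs+\alpha K+1$.

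The output of the rightmost active gate is a uniform nonzero vector, whose right component is nonzero with probability $q^2/(q^2+1)$. So this gate performs a random walk with drift $v$, as in [12, 17], and likewise on the left. Hence an edge is fast with probability at most $CKe^{-\alpha^2K/2}$.

The edges on slab boundaries within distance $2K$ of $F$ can be covered by $CN/K$ disjoint intervals of length at most $K$, such that each interval is within distance $10K$ of boundedly many others. Whether an interval contains a fast edge depends only on the gates within distance $2K$ of it. Splitting the intervals into boundedly many independent families, we find for large $K$ that more than $\alpha N/K$ of them contain a fast edge with probability at most $e^{-N/K}$.

Let $\mathcal E$ be the event that at least one of the following holds:

- more than $\alpha N/K$ of these intervals contain a fast edge;
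- there are more than $\alpha N$ near measurements;
- $\Delta(\omega'_A)>N/10$ or $\Delta(\omega'_B)>N/10$.

For small $p$, the second has probability at most $e^{-N}$. By part (a) and Markov's inequality, the third has probability at most $2\ell q^{-N/20}$. So $\Pr(\mathcal E)\le C\ell e^{-N/K}$ for large $K$. Note that $\mathcal E$ depends only on $\Gamma$ and $\omega'$.

**Outside $\mathcal E$ we have $\Delta(\omega)<N/2$.** Remove the near measurements, which changes $\Delta(\omega)$ by at most $2\alpha N$. Let $\Sigma$ be the set of edges on slab boundaries whose upper end is in $B$, and which carry a vector whose backward evolution meets $F$ in the slab just below. We claim that $|\Sigma|\le C\alpha N$.

A visit which is not in a straight passage is within $K$ steps of a reversal, an end of a wall, an erasable step, or a passage which is not straight. There are at most $5\alpha N/K$ of these objects. So only $C\alpha N$ edges on slab boundaries are within distance $2K$ of such a visit. At most $\alpha N$ edges of $\Sigma$ are fast.

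Consider any other edge of $\Sigma$, and a highest vertex of $F$ which its evolution reaches. This vertex lies on a straight passage. It is reached along a descending path through $B$, which enters it by a half-edge that is not outer. So the whole path lies on the cluster side of the passage.

Backward in time, the passage moves away from this side at speed $v$, up to an error $2\alpha K$. The path moves at speed at most $v$, up to an error $\alpha K+1$. The edge is therefore within $4\alpha K$ of the top end of the passage. Summing over the passages proves the claim.

Let $U_B$ consist of the vectors whose backward evolution in $\omega'$ vanishes on $\Sigma$. It has codimension at most $2|\Sigma|$. The remaining measurements are too far from $F$ to reach it within one slab. So by downward induction on the slabs, these evolutions vanish on $F$.

The subspace $U_A$ is constructed in the same way with time reversed. Here a path through $A$ enters $F$ by an outer half-edge, so it lies on the outer side of the passage which crosses that half-edge. Forward in time, the passage moves away from this side at speed $v$, and the same count applies.

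Lemma 5.4 now gives $\Delta(\omega)\le N/5+C\alpha N$. The constant $C$ does not depend on $\alpha$ or $K$, so this is less than $N/2$ for small $\alpha$.

**Conclusion.** The gates of $\omega$ in $F$ are independent of $\omega'$. By (5.1), the Cauchy–Schwarz inequality and (5.2), every regular system satisfies
$$\mathbb E\big[\mathcal N(\Gamma)\mathbb 1(\Delta\ge N/2)\big]\le q^{|J|}u(\Gamma)\,\mathbb E\big[\xi(\Gamma)\mathbb 1_{\mathcal E}\big]\le q^{|J|}u(\Gamma)\,e^{CpN}\big(C\ell e^{-N/K}\big)^{1/2}.$$
Sum this using Lemma 5.3, and add (5.4) and the bound of Lemma 5.2. Since $\theta$ and $p$ are chosen after $\alpha$ and $K$, we obtain
$$\mathbb E\big[q^\Delta\mathbb 1(\Delta\ge N/2)\big]\le\ell^2e^{-cN}.$$
Finally,
$$\mathbb Eq^{-2S_\ell}\le q^{-3N/2}\,\mathbb Eq^\Delta+q^{-N}\,\mathbb E\big[q^\Delta\mathbb 1(\Delta\ge N/2)\big],$$
and part (a) bounds the first term. ∎

## 6. Loss of memory

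From now on $p$ is fixed, and small enough for Propositions 4.1 and 5.1 with some $\varepsilon<\log q$. Put
$$\ell_0=2\lceil e^{\sqrt N}\rceil,\qquad M=\lceil\log^2N\rceil.$$
In this section we show that after $\ell_0$ steps an arbitrary code behaves like a uniform one. All error terms are uniform in the code $X$ and in $\ell$.

**Proposition 6.1.** *Fix $j\ge1$. For every code $X:L_j\to V^N$ and every $\ell\ge\ell_0$,*
$$\Pr(\operatorname{rk}R_{0,\ell_0}X=j)\,\phi_j(\ell)-o(1)\ \le\ \Pr(\operatorname{rk}R_{0,\ell}X=j)\ \le\ \mathbb 1(\operatorname{rk}X=j)\,\phi_j(\ell-\ell_0)+o(1).$$

The second result is less precise, but applies to exponentially rare events.

**Proposition 6.2.** *(a) For every code $X:L_1\to V^N$,*
$$\Pr(\operatorname{rk}R_{0,\ell_0}X=0)\ge q^{-N}e^{-o(N)}.$$
*(b) For every code $X:L_2\to V^N$,*
$$\Pr\big(\operatorname{rk}R_{0,\ell_0}X=2,\ \operatorname{rk}R_{0,3\ell_0}X=0\big)\le q^{-N}e^{-\delta N+o(N)}.$$

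### 6.1. Uniform patches.

Any nonzero vector in $V^M$ can be moved to the first site by $M-1$ nearest-neighbor gates. So a transvection is a product of $O(M)$ such gates, and any element of $\mathrm{Sp}(V^M)$ is a product of $O(M^2)$ of them. By Lemma 2.1(a) and Witt's theorem, every relation $G:V^M\to V^M$ consists of a symplectic map, a measurement of some sites, and another symplectic map.

Hence there is $D=O(M^2)$ with the following property. For every $G$, some configuration of the gates and measurements touching the sites $1,\dots,M$ during $D$ steps realizes $G$, with all gates that straddle the boundary of this block equal to the identity. Fix one such configuration for each $G$. Each has probability at least $\pi_0=e^{-CM^3}$.

Divide the first $\ell_0$ steps into *slots*. A slot consists of a *lower buffer* of $M$ steps, a *core* of $D$ steps, and an *upper buffer* of $M$ steps. If a core shows the chosen configuration for some $G$, *mark* the slot with probability $\pi_0$ divided by the probability of that configuration, using extra randomness.

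Slots are marked independently, with probability at least $\pi_0$. Given the marks, the buffers have their original law. In each marked slot the block carries an independent uniform relation, which we call a *patch*. We regard it as a uniform Lagrangian in a space of dimension $2w$, where $w=2M$. To *open* a patch is to delete it and leave its legs open.

Put $g=\lceil N/\log N\rceil$. The expected number of marked slots is at least $e^{\sqrt N/2}$, so there are at least $g$ of them except with probability at most $q^{-3N}$.

### 6.2. One patch.

*Proof of Proposition 6.1.* Let $j'=\lceil\log N\rceil$, and let $Y:V^N\to L_{j'}$ be an independent uniform relation. By Lemma 3.1 with time reversed,
$$\Pr(\operatorname{rk}YR_{0,\ell}X=j)=f_j(j')\,\Pr(\operatorname{rk}R_{0,\ell}X=j),\qquad f_j(j')=1-o(1).\tag{6.1}$$
Condition on the first marked slot, whose core consists of the steps $\tau+1,\dots,\tau+D$. Put $X_-=R_{0,\tau}X$ and $X_+=YR_{\tau+D,\ell}$. Opening the patch in the network $YR_{0,\ell}X$ gives a Lagrangian $\Psi\subset E\oplus W$, where $E=L_j\oplus L_{j'}$ and $W$ is the space of the patch.

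By Proposition 4.1, with probability $1-O(q^{j+j'}N\beta^M)=1-o(1)$, no history which vanishes on $W$ crosses either buffer of this slot. This event does not depend on the patch. When it holds, $(\ast)$ shows that
$$\Psi\cap E=\ker X_-\oplus X_+(0).$$
By Lemma 2.1(c), closing the patch then gives a uniform Lagrangian of
$$(\ker X_-)^\perp/\ker X_-\ \oplus\ X_+(0)^\perp/X_+(0).$$
So the conditional probability of rank $j$ is $\mathbb 1(\operatorname{rk}X_-=j)\,f_j(\operatorname{rk}X_+)$.

Given $\tau$, the relation $X_+$ is independent of $X_-$. Composing it with a uniform code and using Lemma 3.1 and (6.1) gives $\mathbb Ef_j(\operatorname{rk}X_+)=f_j(j')\phi_j(\ell-\tau-D)$. Therefore
$$\Pr(\operatorname{rk}R_{0,\ell}X=j)=\mathbb E\big[\mathbb 1(\operatorname{rk}R_{0,\tau}X=j)\,\phi_j(\ell-\tau-D)\big]+o(1).$$
Both inequalities follow, because $0\le\tau\le\tau+D\le\ell_0$, and the rank and $\phi_j$ are nonincreasing in time. ∎

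### 6.3. Many patches.

*Proof of Proposition 6.2.* Condition on the positions of the first $g$ marked slots. Denote their patches by $G_1,\dots,G_g$, and their spaces by $W_1,\dots,W_g$. We work in the network $R_{0,\ell}X$ with its output open, where $\ell=\ell_0$ in (a) and $\ell=3\ell_0$ in (b).

For $J\subset\{1,\dots,g\}$, let $\mathcal B_J$ be the event that some history vanishes on the patches in $J$ and crosses all their lower buffers. It does not depend on the patches in $J$. Proposition 4.1 gives $\Pr(\mathcal B_J)\le q^{N+2}(CN\beta^M)^{|J|}$. Since $gM\ge N\log N$,
$$\sum_{|J|\ge g/(2q+2)}\Pr(\mathcal B_J)\le q^{-3N}.\tag{6.2}$$

*(a)* Let $E=L_1\oplus V^N$. Let $\Psi_i\subset E\oplus W_{i+1}\oplus\dots\oplus W_g$ be the Lagrangian obtained by opening all but the first $i$ patches, and put $I_i=\Psi_i\cap E$. These isotropic subspaces increase with $i$, and $I_g=R_{0,\ell_0}X$. Condition on everything but the patches, and assume that $\mathcal B_{\{1,\dots,g\}}$ fails.

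Suppose first that some element of $I_0$ has a nonzero component in $L_1$. The corresponding history fails to cross some buffer. By $(\ast)$, the rank is then zero whatever the patches are.

Otherwise, fix $a\neq0$ in $L_1$ and put $e=(a,0)\in E$, so that $e\perp I_0$. We claim that on the event $e\perp I_{i-1}$,
$$\mathbb E\Big[\mathbb 1(e\perp I_i)\,q^{\dim I_i-\dim I_{i-1}}\ \Big|\ G_1,\dots,G_{i-1}\Big]\ge\frac12.\tag{6.3}$$

Let $\Theta=\Psi_{i-1}\cap(E\oplus W_i)$ and $I'=\Theta\cap W_i$, and let $U$ be the projection of $\Theta$ to $E/I_{i-1}$. The isotropic space $\Theta$ identifies $U$ with a subspace of $I'^\perp/I'$. Under this identification, $I_i/I_{i-1}$ is the intersection of $U$ with the uniform Lagrangian induced by $G_i$. So every nonzero element of $U$ lies in $I_i/I_{i-1}$ with the same probability, and this probability is at most $1/2$.

Let $\psi$ be a nontrivial additive character of $\mathbb F_q$. The quantity inside the expectation in (6.3) is the sum of $\psi(\langle e,b\rangle)$ over $b\in I_i/I_{i-1}$. The sum of $\psi(\langle e,b\rangle)$ over the nonzero $b\in U$ is at least $-1$. This proves (6.3).

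Iterating, and using $\dim I_g=N+1$, we get $\Pr(e\perp I_g)\ge2^{-g}q^{-N-1}$. Since $I_g$ is Lagrangian, $e\perp I_g$ means that $a\in\ker R_{0,\ell_0}X$. As $g=o(N)$, part (a) follows.

*(b)* On the event in question, there is a two-dimensional space of histories with zero output which maps injectively to $L_2$. By $(\ast)$, each of its nonzero elements crosses every lower buffer. Outside the events in (6.2), each of its $q+1$ lines therefore vanishes on fewer than $g/(2q+2)$ patches. So a basis of the space takes independent values at every patch of some set $J$ with $|J|\ge g/2$.

Fix such a set $J$ and open its patches, obtaining $\Psi_J\subset L_2\oplus W_J\oplus V^N$. Condition on $\Psi_J$, and assume that $\mathcal B_J$ fails. Put $s=N-\dim(\Psi_J\cap V^N)$.

A history representing an element of $\Psi_J\cap V^N$ fails to cross some buffer. By $(\ast)$, its output lies in $R_{0,\ell}(0)$, whatever the patches in $J$ are. Hence $s\ge S_\ell$.

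By Lemma 2.1(a), the space $\Psi_J\cap(L_2\oplus W_J)$ has dimension $2+w|J|-s$. A pair of its elements which is independent at each patch of $J$ is contained in all these patches with probability at most $q^{(1-2w)|J|}$. The expected number of such pairs is thus at most $q^{4+g-2s}$.

Summing over $J$, the probability in (b) is at most
$$2^gq^{4+g}\,\mathbb Eq^{-2S_{3\ell_0}}+2q^{-3N}.$$
Proposition 5.1(b) completes the proof. ∎

## 7. From observables to the limit process

We now find the limits of the observables $\phi_j$ and invert them. Times are rounded down to integers without comment.

**Lemma 7.1.** *Fix $j\ge1$. Uniformly in $\ell,\ell'\ge0$,*
$$\phi_j(\ell+\ell_0)=\phi_j(\ell)+o(1),\qquad\phi_j(\ell+\ell')=\phi_j(\ell)\phi_j(\ell')+o(1).$$

*Proof.* By (3.2) and Proposition 5.1(a), $\phi_j(2\ell_0)=1-o(1)$. Let $X$ be a uniform code, and apply Proposition 6.1 to the code $R_{0,\ell'}X$ and the steps after $\ell'$. By Lemma 3.1, for $\ell\ge\ell_0$ this gives
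$$\phi_j(\ell'+\ell_0)\,\phi_j(\ell)-o(1)\le\phi_j(\ell'+\ell)\le\phi_j(\ell')\,\phi_j(\ell-\ell_0)+o(1).$$
The left inequality with $\ell'=\ell_0$ gives the first claim for $\ell\ge\ell_0$, and for smaller $\ell$ both sides of that claim are $1-o(1)$. The first claim and the display then give the second. ∎

Define
$$T_N=\min\{\ell:\phi_1(\ell)\le e^{-\lambda_1}\}.$$
Proposition 5.1(a) and (3.2) give the lower bound on $T_N$ in Theorem 1.1. Applying Proposition 6.2(a) to consecutive blocks of $\ell_0$ steps gives $T_N\le q^Ne^{o(N)}$.

By Lemma 7.1, $\phi_1(T_N)\to e^{-\lambda_1}$, and then
$$\phi_1(xT_N)\to e^{-\lambda_1x}\tag{7.1}$$
for rational $x>0$. By monotonicity this holds for all $x>0$.

**Lemma 7.2.** *For every $x>0$, we have $\limsup_{N\to\infty}\mathbb Eq^{-2S_{xT_N}}\le Cx^2$.*

*Proof.* Let $X:L_2\to V^N$ be a uniform code, and put $Y_\ell=\operatorname{rk}R_{0,\ell}X$. By Lemma 3.1, $\mathbb Eq^{-2S_{xT_N}}\le\Pr(Y_{xT_N}=0)$. Let $\tau$ be the first time at which $Y_\ell\le1$. If $Y_{xT_N}=0$, one of three events occurs.

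The first is $\tau\le\ell_0$. It has probability $1-\phi_2(\ell_0)=o(1)$.

The second is that $\ell_0<\tau\le xT_N$ and $Y_{\tau+\ell_0}=0$. Then $Y_{(i+1)\ell_0}=2$ and $Y_{(i+3)\ell_0}=0$ for some $0\le i\le xT_N$. By Proposition 6.2(b) and the upper bound on $T_N$, this has probability at most $e^{-\delta N+o(N)}$.

The third is that $\tau\le xT_N$, $Y_{\tau+\ell_0}=1$ and $Y_{\tau+xT_N}=0$. At the stopping time $\tau$, the relation $R_{0,\tau}X$ then has rank one, and after reduction by its kernel it is a code on $L_1$. Apply the lower bound of Proposition 6.1 to this code. The third event has probability at most
$$\big(1-\phi_2(xT_N)\big)\big(1-\phi_1(xT_N)\big)+o(1).$$
By (3.2), $1-\phi_2\le C(1-\phi_1)$. The lemma now follows from (7.1). ∎

*Proof of Theorem 1.1.* By (3.2), Lemma 7.2 and (7.1),
$$1-\phi_j(xT_N)=\frac{\lambda_j}{\lambda_1}\big(1-\phi_1(xT_N)\big)+O(x^2)+o(1)=\lambda_jx+O(x^2)+o(1).$$
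By Lemma 7.1, $\phi_j(xT_N)=\phi_j(xT_N/n)^n+o(1)$ for every fixed $n$. Letting $N\to\infty$ and then $n\to\infty$ gives
$$\phi_j(xT_N)\to e^{-\lambda_jx}\qquad\text{for all }j\ge0\text{ and }x>0.\tag{7.2}$$
Taking expectations in (3.1) gives $\Pr(S_\ell=k)=\sum_jc_{k,j}\phi_j(\ell)$. Since $0\le\phi_j\le1$ and the coefficients are absolutely summable, (7.2) implies (1.1). By Proposition 3.2 this limit is the law of $\mathcal D_x$.

It remains to treat several times. Let $0<x'<x$, and let $\mathcal F$ be generated by the circuit up to time $x'T_N$. Apply the upper bound of Proposition 6.1 to $R_{0,x'T_N}X$, and average over the uniform code $X$. With Lemma 7.1 and (7.2), this gives
$$\mathbb E\big[f_j(S_{xT_N})\mid\mathcal F\big]\le e^{-\lambda_j(x-x')}f_j(S_{x'T_N})+o(1).$$
By (7.2), the expectations of both sides tend to $e^{-\lambda_jx}$. So their difference tends to zero in $L^1$. Applying (3.1) once more,
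$$\Pr(S_{xT_N}=k\mid\mathcal F)-\sum_{j\ge k}c_{k,j}\,e^{-\lambda_j(x-x')}f_j(S_{x'T_N})\to0\quad\text{in }L^1.$$
By Proposition 3.2, the sum is the transition probability of the death process. Induction on the number of times completes the proof. ∎

*Proof of Corollary 1.2.* The event $S_{xT_N}=0$ says that the purification time is at most $xT_N$, and $\mathcal D_x=0$ says that $\sum_i\mathsf e_i\le x$. ∎

*Proof of Corollary 1.3.* Pointwise convergence of laws on $\mathbb Z$ is uniform, so we may replace $S_{xT_N}$ by $\mathcal D_x$. As $k\to\infty$, formula (1.2) and the identity $(t^2;t^2)_\infty=(t;t)_\infty(-t;t)_\infty$ give
$$c_{k,k+m}\to\frac{(-1)^mt^{\binom m2}}{(t;t)_\infty(t;t)_m},$$
with the domination in (3.1). Also $|e^{-\lambda_jx}-e^{-q^jx}|\le x$. So for $k>k_0$ the two probabilities differ by at most $Cx+\eta(k_0)$, where $\eta(k_0)\to0$ as $k_0\to\infty$.

For $k\le k_0$, both probabilities tend to zero uniformly as $x\to0$. For $\mathcal D_x$ this is clear. For $\mathcal L_{t,x}$ it follows from Euler's identity $\sum_{m\ge0}(-1)^mt^{\binom m2}/(t;t)_m=(1;t)_\infty=0$. ∎
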